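\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cU}{\mathcal U}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inte}{\operatorname{int}}

\title[Sinks for almost every parameter]{Sinks for almost every parameter: an obstruction to non-uniform expansion in smooth families of surface maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit an open set of smooth surface maps with critical points in which a generic $C^\infty$ family, with any number of parameters, has infinitely many sinks for Lebesgue almost every parameter. This set contains weakly coupled pairs of strongly chaotic circle maps, for all values of their translation parameters, and also Viana maps whose base has been folded. Hence Jakobson's theorem on the abundance of non-uniform expansion has no robust analogue for these systems.
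\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth map $F$ of a compact manifold is \emph{non-uniformly expanding} (NUE) if
\begin{equation}\label{nue}
\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\log\|DF(F^jz)^{-1}\|<0
\end{equation}
for Lebesgue almost every $z$. Quantitative forms of this condition, together with a control of the recurrence to the critical set, give absolutely continuous invariant measures \cite{ABV} and rates of mixing \cite{ALP,Go}. Along random orbits they give stochastic stability \cite{AA} and the almost sure mixing rates of Li and Vilarinho \cite{LV}. Recent work \cite{De,BB} obtains invariant measures from expansion under fewer side conditions. All these results take expansion as a hypothesis, so their scope depends on how often it occurs.

With critical points there are two classical sources of examples, and both are used in \cite{LV}. In dimension one, Jakobson's theorem \cite{Ja,BC} gives a positive measure set of NUE parameters in the quadratic family. The theorem is robust: it holds for every nearby family. See \cite{WY} for multimodal families such as $x\mapsto x+a+L\sin x$ with $L$ large. In dimension two, Viana \cite{Vi} found an open set of NUE maps by forcing a quadratic map with a uniformly expanding circle map. Some skew products with a critical base are also known to have two positive exponents \cite{GS}. The natural next question is whether there is a Jakobson theorem for surface maps that fold in both directions, such as two chaotic one-dimensional maps acting on each other.

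We show that the robust form of such a theorem fails. There is an open set $\cU$ of surface maps in which \emph{every} family is $C^\infty$-approximated by families having infinitely many sinks for almost every parameter. For suitable large $K$ and $L$, the set $\cU$ contains the whole family
\begin{equation}\label{coupled}
F_{a,b}(x,y)=(x+a+L\sin x+\alpha\sin y,\ \ y+b+K\sin y+\alpha\sin x),\qquad (a,b)\in\TT^2,
\end{equation}
where $\TT=\RR/2\pi\ZZ$ and the coupling $\alpha>0$ may be prescribed as small as we like.

The result also bears on the conjectures of Pugh--Shub \cite{PS} and Palis \cite{Pa} that the coexistence of infinitely many sinks, discovered by Newhouse \cite{Ne}, has zero measure in typical families. The closest earlier work is that of Berger \cite{Be1,Be2}; see also \cite{BR}. He constructed open sets of families of local diffeomorphisms in which, generically, every parameter has infinitely many sinks. There the number of derivatives with respect to the parameter is finite, and the open set of families is built for that number. Berger, Crovisier and Pujals \cite{BCP} treat arbitrary families in an open set of maps, in finite regularity, and obtain sets of parameters that are large in the topological sense. To our knowledge, Theorem \ref{thA} is the first full measure result in the $C^\infty$ topology on families, and the first that imposes no condition on the dependence on the parameter.

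We borrow the notion of blender from Bonatti and D\'iaz \cite{BD}. From \cite{Be1,Be2} we borrow the idea of letting a blender act on jets with respect to the parameter (a \emph{parablender}), and the use of a source to turn connections into tangencies. The new step is an induction on the coefficients of the jet. It shows that one fixed blender, combined with a source that reverses its weak direction, is typically a parablender of any prescribed order.

Our result concerns Baire generic families. It does not decide whether the particular family \eqref{coupled}, or a family chosen at random, has a positive measure set of NUE parameters.

Definitions are given in \S\ref{s.def} and the main results in \S\ref{s.main}. In \S\ref{s.str} we reduce Theorem \ref{thA} to two propositions, which are proved in \S\ref{s.cov} and \S\ref{s.sink}. The examples are treated in \S\ref{s.app}.

\section{Families of maps and folded blenders}\label{s.def}

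Let $M$ be a compact surface, possibly with boundary. All maps are $C^\infty$ and send $M$ into its interior. A \emph{family} is a $C^\infty$ map $(t,z)\mapsto F_t(z)$ defined on $[0,1]^k\times M$. The families with values in a given open set of maps form a Baire space for the $C^\infty$ topology. A \emph{sink} is a periodic orbit whose eigenvalues have modulus less than one.

We use the maximum norm on $\RR^2$ and write $e_2=(0,1)$. A vector $v$, or the line it spans, is \emph{vertical} if $|v_1|<|v_2|$ and \emph{horizontal} if $|v_2|<|v_1|$. A \emph{vertical graph} is a curve $x=\gamma(y)$ with $|\gamma'|<1$. Put
$$D=[-1,1]\times[-2,2],\quad \hat D=[-1,1]\times[-4,4],\quad \ell_0(y)=-\tfrac12y,\quad \ell_\pm(y)=\tfrac32\big(y\mp\tfrac12\big).$$
Fix a sufficiently small absolute constant $\eta>0$. The constants implied in $O(\eta)$ are absolute. Suppose that a chart identifies $\hat D$ with a subset of $\inte M$, and consider the following condition on a map $F$.

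\begin{itemize}
\item[(F$_1$)] For $i\in\{0,+,-\}$ there are $n_i\ge1$ and smooth maps $h_i\colon D\to\inte\hat D$ with $F^{n_i}\circ h_i=\id$. Each $h_i$ is at $C^1$ distance less than $\eta$ from a map $(x,y)\mapsto(x_i,\ell_i(y))$, with $x_i$ constant. The sets $h_i(D)$ are pairwise disjoint, and $F^j(h_i(D))\cap\hat D=\emptyset$ for $0<j<n_i$.
\end{itemize}

Then each $Dh_i$ preserves vertical vectors, and its inverse preserves horizontal ones. The map $h_0$ is a contraction of $D$, and its fixed point $q$ is a source of $F$. Let $E^c$ be the vertical eigenline of $Dh_0(q)$. There is a unique horizontal line field $E^{uu}$ on $D$ with $Dh_0(z)E^{uu}(z)=E^{uu}(h_0(z))$, the strong unstable direction of $q$. There is also a unique vertical graph $W=\{x=\gamma^s(y),\ |y|\le2\}$ with $h_+(W)\supset W$, the local stable manifold of a saddle. These objects are smooth, and depend continuously on $F$ and smoothly on parameters; see \S\ref{s.graph}.

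Put $\Psi(x,y)=x-\gamma^s(y)$ and let $X$ be a vector field spanning $E^{uu}$. A zero of a map to $\RR^2$ is \emph{non-degenerate} if the derivative there is invertible.

\begin{itemize}
\item[(F$_2$)] For some $m\ge1$, the map $(\det DF^m,\ \Psi\circ F^m)$ has a non-degenerate zero $c$, with $c,F^m(c)\in\inte D$. Moreover $DF^m(c)$ has vertical kernel and horizontal image.
\item[(F$_3$)] For some $m'\ge1$, the map $(\Psi\circ F^{m'},\ X(\Psi\circ F^{m'}))$ has a non-degenerate zero $c'$, with $c',F^{m'}(c')\in\inte D$.
\end{itemize}

Condition (F$_2$) says that a curve of critical values crosses $W$. Condition (F$_3$) says that a preimage of $W$ has a quadratic tangency with $E^{uu}$.

\begin{Definition}
A map has a \emph{folded blender} if it satisfies (F$_1$)--(F$_3$) in some chart. We denote by $\cU$ the set of such maps.
\end{Definition}

The three conditions persist under perturbation, so $\cU$ is open.

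\section{Main results}\label{s.main}

\begin{maintheorem}\label{thA}
Let $k\ge1$. In the space of $C^\infty$ families $(F_t)_{t\in[0,1]^k}$ with values in $\cU$ there is a residual subset whose elements have infinitely many sinks for Lebesgue almost every $t$.
\end{maintheorem}

\begin{maintheorem}\label{thB}
The following maps belong to $\cU$.
\begin{enumerate}
\item[(i)] Given $0<\alpha\le1$ and $K\ge400\alpha^{-2}$, the maps \eqref{coupled}, for all sufficiently large $L$ and all $(a,b)\in\TT^2$.
\item[(ii)] Given $d\in\ZZ$, a small $\alpha>0$, and $p_0\in(1,2)$ such that $0$ is strictly preperiodic for $Q(y)=p_0-y^2$, the maps
$$(x,y)\mapsto(dx+a+L\sin x+\alpha y,\ \ Q(y)+\alpha\sin x)$$
of $\TT\times I$, for all sufficiently large $L$ and all $a\in\TT$. Here $I\ni0$ is a compact interval with $Q(I)\subset\inte I$.
\end{enumerate}
\end{maintheorem}

For $L=0$ and $d\ge16$, and without the term $\alpha y$, the maps in (ii) are Viana maps.

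\begin{maincorollary}\label{corC}
For constants as in Theorem \ref{thB}(i), a generic $C^\infty$ family near \eqref{coupled} has the following property. For almost every parameter the map is neither transitive nor NUE, and none of its sufficiently small random perturbations is NUE on random orbits.
\end{maincorollary}

As in \cite{LV}, a small random perturbation is a random composition of maps $C^2$-close to the given one. A sink has a neighbourhood which all such compositions preserve, and in which their derivatives decay exponentially. So \eqref{nue} fails there, and the corollary follows from the two theorems.

\section{The strategy: an overview}\label{s.str}

To make a sink persist on a parameter ball of radius $\delta$, we close an orbit by a perturbation supported over that ball. This perturbation is $C^r$-small if the closing error is $O(\delta^{r+1})$. We therefore need orbits that connect to order $r$ in the parameter, for every $r$ and at almost every parameter.

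Call a family indexed by a closed cube \emph{local} if (F$_1$)--(F$_3$) hold in one chart, with the same integers, and with $h_i,c,c'$ depending smoothly on $t$. A family in $\cU$ is local on every small enough cube. We often omit $t$ from the notation.

\subsection{The induced scheme on jets}

A word $w=i_1\dots i_n$ in the letters $0,+,-$ acts by $h_w=h_{i_n}\circ\dots\circ h_{i_1}$. It is \emph{admissible} at $z$ if $z$ and all its successive images lie in $\inte D$. Its \emph{multiplier} $\lambda_w$ at $z$ is the lower right entry of $Dh_w(z)$.

Fix $r\ge1$ and a parameter $t_0$, and put $\tau=t-t_0$. List the multi-indices of degree at most $r$ as $\beta_0=0,\beta_1,\dots,\beta_N$, in order of non-decreasing degree. Let $J_l$ be the space of \emph{jets}
$$\zeta(\tau)=\sum_{j\le l}z_j\tau^{\beta_j},\qquad z_j\in\RR^2,$$
with \emph{base point} $z_0$. The omitted monomials span an ideal. Hence each $h_i$ acts on the jets with $z_0\in\inte D$, by truncation of the Taylor expansion of $h_{i,t}(\zeta(\tau))$. Admissibility and multipliers refer to the base point and to $t=t_0$. We write $\mathbf q$ for the jet of the source $q(t)$.

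\begin{Definition}
Property (B$_l$) holds at $t_0$ if there is a bounded open set $Z\subset J_l$ containing $\mathbf q$ such that:
\begin{enumerate}
\item the base points of $\bar Z$ lie in $(-1,1)\times[-1,1]$;
\item every $\zeta\in\bar Z$ has an admissible word $w$ with $h_w(\zeta)\in Z$ and $|\lambda_w|>2$.
\end{enumerate}
We call (B$_N$) the \emph{covering property of order $r$}.
\end{Definition}

\begin{Proposition}\label{p.cov}
Let $(F_t)$ be a local family and $r\ge1$. There are families $(\kappa_t)$ of diffeomorphisms supported in $D$, polynomial in $t$ and arbitrarily $C^\infty$-close to the identity, such that $(F_t\circ\kappa_t^{-1})$ has the covering property of order $r$ at almost every parameter.
\end{Proposition}

\subsection{Persistent sinks}

\begin{Proposition}\label{p.sink}
Suppose that a local family has the covering property of order $r$ at an interior parameter $t_0$, and let $\varepsilon>0$. For every small enough $\delta>0$ there is a $C^\infty$ perturbation of the family, supported over the ball $B(t_0,\delta)$ and of $C^r$ size less than $\varepsilon$, which has a sink of period greater than $1/\varepsilon$ for every $t\in B(t_0,(1-\varepsilon)\delta)$.
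\end{Proposition}

\subsection{Going back to the initial family}

\begin{proof}[Proof of Theorem \ref{thA}]
Let $\mathcal O_n$ be the set of families in $\cU$ for which the parameters having a sink of period at least $n$ have measure greater than $1-1/n$. It is open, because sinks persist. It suffices to show that it is dense.

Take a family in $\cU$, an integer $r$ and a small $\varepsilon>0$. Choose finitely many disjoint closed cubes, of total measure greater than $1-\varepsilon$, on each of which the family is local. Apply Proposition \ref{p.cov} on each cube, and extend the perturbations by cut-off functions in $t$. The new family is $\varepsilon$-close to the old one in $C^r$, and Proposition \ref{p.sink} applies to it at almost every point of the cubes.

By Vitali's covering theorem, finitely many disjoint balls provided by that proposition have total measure greater than $1-2\varepsilon$. Perform the corresponding perturbations together. The result is $2\varepsilon$-close in $C^r$ to the initial family. It has sinks of period greater than $1/\varepsilon$ on a set of measure at least $(1-2\varepsilon)(1-\varepsilon)^k$. Since $r$ and $\varepsilon$ are arbitrary, $\mathcal O_n$ is dense in the $C^\infty$ topology.
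\end{proof}

\section{Applications}\label{s.app}

\subsection{A criterion}

Let $Y$ be the circle or a compact interval, and consider the map
$$F(x,y)=(dx+a+L\sin x+u(y),\ \ \psi(y)+\alpha\sin x)$$
of $\TT\times Y$. We assume that $u$ is not constant on any interval, that $\psi$ has finitely many critical points, and that $\psi(Y)+[-\alpha,\alpha]\subset\inte Y$. A \emph{chain} is a sequence $y_0,\dots,y_n$, with $n\ge1$, such that $|y_{j+1}-\psi(y_j)|<\alpha/3$ for all $j$ and $\psi'(y_j)\ne0$ for $0<j<n$. Thus a chain is a piece of a random orbit of $\psi$.

\begin{Proposition}\label{p.crit}
Suppose that $\psi$ has a non-degenerate critical point $y_c$ and a repelling periodic point $y_p$. Suppose that there are a chain from every point of $Y$ to $y_c$, and a chain from $y_c$ to $y_p$. Then $F\in\cU$ for all large $L$ and all $a$. The lower bound on $L$ is locally uniform when a constant is added to $\psi$.
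\end{Proposition}

\begin{proof}
Put $a'=d\pi/2+a+L\in\TT$. We fix $a'$ and let $L\to\infty$. The choices below vary continuously, and the estimates are uniform, when $a'$ is changed slightly or a small constant is added to $\psi$. So the stated uniformity follows by compactness. Choose $y_*$ close to $y_p$ with
$$\psi'(y_*)\neq0,\qquad u'(y_*)\ne0,\qquad \cos(a'+u(y_*))\ne0 .$$

\emph{Loops in the fibre.} The point $y_*$ has preimages converging to $y_p$ along the repelling orbit. So there are chains from $y_c$ to $y_*$ for which the product of $|\psi'|$ over the intermediate points is arbitrarily large. Start from $y_*$, jump to a non-critical point within $\alpha/3$ of $\psi(y_*)$, follow a chain to $y_c$, and return to $y_*$ by one of these chains. By displacing the entry $y_c$ slightly, we can give the product of $\psi'$ along this loop any value in $[-2,2]$, while all jumps $v_j=y_{j+1}-\psi(y_j)$ satisfy $|v_j|<\alpha/2$.

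Take three such loops, with distinct first jumps and with products $-2$, $2/3$ and $2/3$. Let $G_0,G_+,G_-$ be the corresponding compositions of the maps $\psi+v_j$. Add $\pm\rho/2$ to the last jump of $G_\pm$. In the coordinate $(y-y_*)/\rho$, the local inverses $G_i^{-1}$ converge to $\ell_i$ in $C^1$ as $\rho\to0$. Fix a small $\rho$, and identify $\hat D$ affinely with $[-1,2]\times[y_*-4\rho,y_*+4\rho]$. Write $v_j=\alpha\sin\xi_j$, with $|\xi_0|<\pi/6$ and $|\xi_j-\pi|<\pi/6$ for $j\ge1$.

\emph{Realizing the jumps.} Suppose that $\cos\xi\ne0$. For $x'$ in a bounded interval, the equation $dx+a+L\sin x+u(y)=x'\pmod{2\pi}$ has a solution $x=\xi+O(1/L)$, with the same bound for all its derivatives in $(x',y)$. To see this, choose the multiple of $2\pi$ nearest to $L\sin\xi$ and divide by $L$. Now let $\xi_0,\dots,\xi_{n-1}$ be such points, and let $G$ be the composition of the maps $\psi+\alpha\sin\xi_j$. The implicit function theorem gives functions $A,B$ with
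\begin{equation}\label{cross}
F^n(A(x,y),y)=(x,B(x,y)),\qquad A\to\xi_0,\quad B\to G(y)\quad\text{in }C^\infty
\end{equation}
as $L\to\infty$. The intermediate abscissas tend to the $\xi_j$. The map $(x,y)\mapsto(A(x,y),y)$ has a smooth left inverse, so $(x,y)$ are coordinates on its image.

\emph{Condition} (F$_1$). For the three loops, \eqref{cross} gives inverse branches converging to $(\xi_0,G_i^{-1}(y))$. The three values of $\xi_0$ are distinct and lie in $(-1,2)$, and the other $\xi_j$ lie outside $[-1,2]$. This proves (F$_1$). By \S\ref{s.graph}, $\gamma^s$ converges in $C^\infty$ to a constant $\xi^+$, and $E^{uu}$ converges to the direction of the $x$ axis.

\emph{Condition} (F$_2$). Use a loop that passes exactly through $y_c$. Then $G(y_*)=y_*$, $G'(y_*)=0$ and $G''(y_*)\ne0$. In the coordinates of \eqref{cross}, and up to non-vanishing factors, the two functions in (F$_2$) are $\partial_yB$ and $x-\gamma^s(B)$. They converge to $G'(y)$ and $x-\xi^+$, so they have a non-degenerate common zero. There the kernel of $DF^n$ is spanned by $(\partial_yA,1)$ and its image by $(1,\partial_xB)$. These vectors are vertical and horizontal, respectively.

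\emph{Condition} (F$_3$). Put $(\xi',y')=F(\pi/2,y_*)$, so that $\xi'=a'+u(y_*)$ and $\cos\xi'\neq0$. Join $\psi(y')+\alpha\sin\xi'$ to $y_*$ by two chains meeting at $y_c$. Apply \eqref{cross} to the sequence formed by $\xi'$ and the abscissas that realize these chains. It shows that $\Psi\circ F^n$ vanishes, with non-zero gradient, on a graph $x=\omega(y)$ defined near $y'$, where $\omega\to\xi'$ in $C^\infty$.

Near the corresponding part of its zero set, $\Psi\circ F^{n+1}$ is therefore a non-vanishing multiple of
$$dx+a+L\sin x+u(y)-\omega(\psi(y)+\alpha\sin x)\pmod{2\pi}.$$
Set $x=\pi/2+s/\sqrt L$. In the variables $(s,y)$ this function converges in $C^2$ to $-s^2/2+u(y)-u(y_*)$, and $E^{uu}$ converges in $C^1$ to the direction of $\partial_s$. Since $u'(y_*)\neq0$, the limit pair $(-s^2/2+u(y)-u(y_*),\,-s)$ has a non-degenerate zero at $(0,y_*)$. This gives (F$_3$).
\end{proof}

\subsection{Coupled circle maps}

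Let $\psi(y)=y+b+K\sin y$ and $u(y)=\alpha\sin y$. The critical points of $\psi$ are non-degenerate. Every open interval of length $2\alpha/3$ contains one of length $\alpha/6$ on which $|\cos y|\ge\alpha/7$. There $|\psi'|\ge56/\alpha$, so the image of this subinterval has length greater than $9$. It follows that any point can be joined to any other by a chain of two steps. It also follows that the subinterval contains a repelling fixed point. Proposition \ref{p.crit} and compactness in $b$ give Theorem \ref{thB}(i).

\begin{Remark}
These maps do expand on average. Let $L\ge K$, and add to each iterate an independent noise, uniform in $[-\sigma,\sigma]^2$. We have $\|DF^{-1}\|\le4L/|\det DF|$, and $\det DF/(LK)$ is a bounded function of the form $(A_1\cos y+A_2)\cos x+A_3(y)$ with $A_1\ge1/2$. So the logarithm of its modulus has bounded mean and variance on squares of side $2\sigma$, with bounds depending only on $\sigma$. By the strong law for martingales, the limit in \eqref{nue} along random orbits is at most $C(\sigma)-\log K$. For large $K$, then, the expansion holds at noise level $\sigma$. By Corollary \ref{corC}, it is lost in generic nearby families as the noise tends to zero.
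\end{Remark}

\subsection{Viana maps with a folded base}

Let $\psi=Q$ and $u(y)=\alpha y$. All periodic orbits of $Q$ are repelling and $Q$ has no wandering intervals, so the preimages of $0$ are dense in $I$; see \cite[Chapter II]{MS}. Hence every point can be joined to $0$ by a chain. The orbit of $0$ is a chain to a repelling periodic point. Proposition \ref{p.crit} gives Theorem \ref{thB}(ii).

\section{The covering property for jets}\label{s.cov}

In this section we prove Proposition \ref{p.cov} by induction on $l$.

\subsection{Words and blocks}

Each $Dh_i$, and also its transpose, maps the vertical cone into a cone of width $O(\eta)$ around $e_2$. Hence, for every non-empty admissible word $w$, the other three entries of $Dh_w$ are $O(\eta)|\lambda_w|$. Consequently
\begin{equation}\label{mult}
Dh_w\,p=\lambda_w\big(p_2e_2+O(\eta)|p|\big),\qquad \lambda_{ww'}=(1+O(\eta))\lambda_w\lambda_{w'},
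\end{equation}
where multipliers are evaluated along the orbit. The $h_i$ are injective and have disjoint images, so for every $n\ge1$:
\begin{equation}\label{sep}
\text{if } h_w(z)\in h_\pm h_0^n(D),\text{ then one of the words $w$ and $0^n\pm$ is a suffix of the other.}
\end{equation}

For $l\ge1$ write $J_l=J_{l-1}\times\RR^2$. By the chain rule, words act by
$$h_w(\zeta,p)=\big(h_w(\zeta),\ Dh_w\,p+b_w(\zeta)\big),$$
where $b_w$ is continuous. In particular, by induction on $l$, the iterates $h_0^n$ converge to $\mathbf q$ uniformly on compact sets of jets.

Property (B$_0$) always holds. Take $Z=(-\xi,\xi)\times(-1,1)$, with $\xi<1$ such that all the sets $h_i(D)$ lie in $\{|x|<\xi\}$. For a point of $\bar Z$, apply $h_+$ if $y\ge0$ and $h_-$ otherwise. The image lies in $Z$, and two such steps have multiplier close to $9/4$.

Suppose that (B$_l$) holds. By compactness, finitely many words suffice in its definition, each of them used on a compact subset of $\bar Z$. We call them \emph{blocks}. This shows that (B$_l$) is an open condition on the family and on $t_0$. From any jet in $\bar Z$ we can apply blocks indefinitely, and all the intermediate jets stay in a compact set with base points in $\inte D$.

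Choose $m_0$ with $h_0^{m_0}h_\pm(\mathbf q)\in Z$. Every block contains a non-zero letter. So there is $m_1$ such that
\begin{equation}\label{runs}
\text{$0^{m_1}$ does not occur in any word made of $0^{m_0}$ followed by blocks.}
\end{equation}

\subsection{Returns to the source}

Let $l\ge1$ and assume (B$_{l-1}$), with the set $Z\subset J_{l-1}$. We denote by $C$ constants which may depend on the family, on $t_0$ and on the blocks. The next lemma brings the lower coefficients as close to $\mathbf q$ as we like, at a bounded cost in the new coefficient.

\begin{Lemma}\label{l.ret}
Let $\zeta\in\bar Z$, let $U$ be a neighbourhood of $\mathbf q$ in $J_{l-1}$, and let $\Lambda\ne0$. There is an admissible word $w$, made of blocks followed by zeros, such that
$$h_w(\zeta)\in U,\qquad \lambda_w/\Lambda\in[1,5],\qquad |b_w(\zeta)|\le C(1+|\Lambda|).$$
The constant $C$, and a compact set containing all the intermediate jets, are independent of $\zeta$, $U$ and $\Lambda$.
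\end{Lemma}

\begin{proof}
Apply $n$ blocks. By \eqref{mult} the multiplier has modulus at least $1.9^n$. Each further zero multiplies it by $-\frac12(1+O(\eta))$. So for large $n$, a suitable number of zeros gives $\lambda_w/\Lambda\in[1,5]$. This number tends to infinity with $n$, so $h_w(\zeta)\in U$ for large $n$.

The intermediate jets stay in a fixed compact set, on which the translation terms of single letters are bounded. Let $\lambda^{(i)}$ be the multiplier of the first $i$ letters. By \eqref{mult},
$$|b_w|\le C|\lambda_w|\sum_i|\lambda^{(i)}|^{-1}.$$
The numbers $|\lambda^{(i)}|$ grow geometrically along the blocks, up to bounded factors, and then decrease geometrically to $|\lambda_w|$. Hence the sum is at most $C(1+|\lambda_w|^{-1})$.
\end{proof}

Fix a neighbourhood $U\subset Z$ of $\mathbf q$ with $h_0^{m_0}h_+(\bar U)\subset Z$. We define words $W_0,W_1,\dots$, admissible at $\mathbf q$, starting with the empty word. To obtain $W_{j+1}$, append $+0^{m_0}$ to $W_j$, and let $\mu$ be the multiplier so far. Then append a word given by Lemma \ref{l.ret} for $U$ and $\Lambda=1/\mu$. We call the letter $+$ that follows $W_j$ \emph{marked}. By construction,
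\begin{equation}\label{Wj}
h_{W_j}(\mathbf q)\in U,\qquad \lambda_{W_j}\in[0.9,6].
\end{equation}
The choice of these words depends only on the action on $J_{l-1}$. Their \emph{drift} is the sequence
$$\theta_j=\big(b_{W_j}(\mathbf q)\big)_2\big/\lambda_{W_j}.$$

\begin{Lemma}\label{l.drift}
If the drift is unbounded, then \textup{(B$_l$)} holds.
\end{Lemma}

\begin{proof}
Along the words $W_j$ the translation terms of single letters are bounded, say by $C_1$. Suppose that $|p_1|\le|p_2|+2C_1$. The image $p'$ of $p$ under one letter satisfies
$$|p'_1|\le2\eta(|p_2|+C_1)+C_1,\qquad |p'_2|\ge|p_2|/3-(1+2\eta)C_1,$$
and so $|p_1'|\le6\eta|p_2'|+2C_1$. Starting from $p=0$, we deduce that
\begin{equation}\label{bW}
|b_{W_j}(\mathbf q)-\lambda_{W_j}\theta_je_2|\le O(\eta)|\theta_j|+C .
\end{equation}
The word leading from $W_j$ to $W_{j+1}$ has a bounded translation term, by Lemma \ref{l.ret}. So \eqref{mult}, \eqref{Wj} and \eqref{bW} give
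$$|\theta_{j+1}-\theta_j|\le O(\eta)|\theta_j|+C,\qquad\theta_0=0 .$$

Assume that $\sup\theta_j=+\infty$; the other case is symmetric. Let $R$ be large. For $\varrho\in[0,15R]$, the first index $j$ with $\theta_j\ge\varrho$ satisfies
\begin{equation}\label{hit}
|\theta_j-\varrho|\le O(\eta)R+C .
\end{equation}
Only finitely many indices occur in this way. Choose a neighbourhood $U'$ of $\mathbf q$ on which the corresponding words $W_j$ are admissible, take values in $Z$ and have multiplier greater than $0.8$. We also require that on $U'$ the terms $b_{W_j}$ vary by at most $1$, and the matrices $Dh_{W_j}$ by at most $1/R$.

We claim that $Z'=Z\times\{|p|<R\}$ satisfies (B$_l$). For large $R$ it contains the jet of the source. Let $(\zeta,p)\in\bar Z'$. Apply Lemma \ref{l.ret} with $U'$ and $\Lambda=\pm3$, choosing the sign so that $\varrho=-\lambda_wp_2\ge0$. Then $\varrho\le15R$. By \eqref{mult}, the last coordinate $p'$ of $h_w(\zeta,p)$ satisfies
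$$|p'+\varrho e_2|\le O(\eta)R+C .$$
Here $C$ does not depend on $U'$, and hence does not depend on $R$. Now apply $W_j$, with $j$ as in \eqref{hit}. By \eqref{mult} and \eqref{bW}, the last coordinate becomes $p''$ with
$$|p''|\le\lambda_{W_j}|\theta_j-\varrho|+O(\eta)R+C\le O(\eta)R+C .$$
As $\eta$ is small, $|p''|<R$ for large $R$. Thus $wW_j$ sends $(\zeta,p)$ into $Z'$. Its multiplier has modulus at least $3\cdot0.8\,(1-O(\eta))>2$.
\end{proof}

\subsection{The drift is almost surely unbounded}

\begin{proof}[Proof of Proposition \ref{p.cov}]
Choose smooth functions $\chi_1,\chi_2,\dots$, compactly supported in $\inte D$, with the following property. For every point of $\inte D$ and every neighbourhood of it, some $\chi_n$ is supported in the neighbourhood and equals $1$ near the point. Put
$$\kappa_t(z)=z+\sum_nP_n(t)\chi_n(z)\,e_2 .$$
Here the $P_n$ are random polynomials of degree at most $r$, with independent coefficients uniform in $[-\varepsilon_n,\varepsilon_n]$. If the $\varepsilon_n>0$ are small enough, $(\kappa_t)$ always lies in a prescribed $C^\infty$ neighbourhood of the identity. By the last clause of (F$_1$), the inverse branches of $F_t\circ\kappa_t^{-1}$ are $\kappa_t\circ h_{i,t}$. From now on the notation refers to the perturbed family.

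By Fubini's theorem, it suffices to show that (B$_N$) holds almost surely at each fixed $t_0$. Write $P_n(t)=\sum_ls_{n,l}\tau^{\beta_l}$. The vectors $(s_{n,l})_l$ are independent and have densities. For $l\ge1$, let $E$ be the Borel set of sequences $s$ for which (B$_{l-1}$) holds and (B$_l$) fails. We must show that $E$ is null.

Let $s\in E$. Choose $n$ such that $\chi=\chi_n\circ\kappa_{t_0}^{-1}$ is supported in $h_+h_0^{m_1}(\inte D)$ and equals $1$ near $h_+(q)$. Construct the words $W_j$ with $U$ so small that $\chi=1$ at every point reached by a marked letter. By \eqref{sep} and \eqref{runs}, $\chi$ vanishes at all the other points of the orbit of $q$ along these words.

Now add $\sigma$ to $s_{n,l}$. The action on $J_{l-1}$ is unchanged, so we may keep the same words. The translation term of each letter changes by $\sigma\chi(z)e_2$, where $z$ is the base point reached. By \eqref{mult}, $\theta_j$ changes by
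$$\sigma\sum_{i<j}\frac{1+O(\eta)}{\frac32\lambda_{W_i}},$$
and this sum is at least $j/10$ by \eqref{Wj}. Since $s\in E$, Lemma \ref{l.drift} shows that the drift is bounded for $\sigma=0$. So it is unbounded for every $\sigma\ne0$, and then (B$_l$) holds.

Thus $s$ is the only point of $E$ on the line through $s$ in the direction of $s_{n,l}$. Let $E_n$ be the set of points of $E$ whose line in that direction meets $E$ in a set of zero length. Each $E_n$ is null by Fubini's theorem, and we have shown that $E=\bigcup_nE_n$.
\end{proof}

\section{Construction of the sinks}\label{s.sink}

In this section we prove Proposition \ref{p.sink}.

\subsection{Graph transforms with parameters}\label{s.graph}

We recall some standard estimates; compare \cite{HPS}. A sequence of functions is \emph{bounded in $C^\infty$} if each of its derivatives is uniformly bounded. For such a sequence, uniform convergence implies $C^\infty$ convergence. Consider a recursion
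$$u_n(t,z)=\Phi_n\big(t,z,u_{n-1}(t,g_n(t,z))\big),$$
where $\Phi_n$ and $g_n$ are bounded in $C^\infty$, $\|D_u\Phi_n\|\le3/4$ and $\|D_zg_n\|\le1$. Order the derivatives first by total order, and then by the number of derivatives in $t$. By the chain rule, each derivative of $u_n$ is bounded by $3/4$ times the same derivative of $u_{n-1}$, plus a polynomial in earlier ones. So $(u_n)$ is bounded in $C^\infty$. We use this in three ways.

\begin{itemize}
\item[(a)] Compositions of uniform contractions that are bounded in $C^\infty$ are again bounded in $C^\infty$. Under $h_0^j$, a smooth family of points with vertical lines converges in $C^\infty$ to $(q(t),E^c(t))$.
\item[(b)] On slopes of horizontal lines, $Dh_0^{-1}$ contracts by a factor $O(\eta)$. So the pull-backs by $h_0^j$ of a smooth horizontal line field on $D$ converge to $E^{uu}$, in $C^\infty$ in $(t,z)$.
\item[(c)] Let vertical graphs $\gamma_n$ be related by
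$$h\big(\gamma_{n-1}(t,g_n(t,y)),\,g_n(t,y)\big)=(\gamma_n(t,y),y),\qquad|\partial_yg_n|\le3/4,$$
where $h$ ranges over finitely many words. Differentiate, and eliminate the top derivative of $g_n$. This expresses $\partial_t^\beta\partial_y^j\gamma_n$ as $\nu\,(\partial_yg_n)^j\,\partial_t^\beta\partial_y^j\gamma_{n-1}$ plus earlier terms, where $\nu=\det Dh\cdot\partial_yg_n$. The factor $\nu$ is multiplicative and is $O(\eta)$ for each letter. So $\gamma_n$ and $g_n$ are bounded in $C^\infty$.
\end{itemize}

The first column of $Dh_i$ is $O(\eta)$. So each letter multiplies the horizontal distance from a point to a vertical graph by $O(\eta)$. Together with (c), this shows that vertical graphs over $[-2,2]$ converge in $C^\infty$ to $\gamma^s$ under iteration of $h_+$. All these estimates depend only on bounds for the derivatives of the $h_i$, which gives the continuity used in \S\ref{s.def} and \S\ref{s.app}.

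\subsection{Connections of order $r$}

Assume the covering property of order $r$ at $t_0$. Put $o_\pm(t)=h_\pm(q(t))$. Let $v_\pm(t)$ be the vertical vector with second coordinate $1$ that spans $Dh_\pm E^c(t)$.

\begin{Lemma}\label{l.con}
There are $\delta_0>0$, disjoint neighbourhoods $U_\pm\subset h_\pm(D)$ of $o_\pm(t_0)$, integers $N_n^\pm$, vertical graphs $\gamma_n^\pm(t,y)$ and functions $\varphi_n^\pm(t,y)$, defined for $|\tau|\le\delta_0$ and $|y|\le2$, such that:
\begin{enumerate}
\item $F_t^{N_n^\pm}(\gamma_n^\pm(t,y),y)=o_\pm(t)+\varphi_n^\pm(t,y)v_\pm(t)$, and near the graph this iterate is the inverse of a word;
\item before time $N_n^\pm$ these orbits avoid $U_+\cup U_-$;
\item $\gamma_n^\pm\to\gamma^s$ in $C^\infty$, and the functions $\varphi_n^\pm$ are bounded in $C^\infty$;
\item $|\varphi_n^\pm(t,y)|\le C|\tau|^{r+1}+C(3/4)^n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
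Fix a sign and omit it. Let $\zeta_0\in Z$ be the jet of $h_0^{m_0}(o(t))$. Choose blocks $w_1,w_2,\dots$ with $\zeta_n=h_{w_n}(\zeta_{n-1})\in Z$. Regard the $\zeta_n$ as polynomials in $\tau$, and denote their ordinates by $y_n(\tau)$. Their coefficients are bounded, so
$$h_{w_n,t}(\zeta_{n-1}(\tau))=\zeta_n(\tau)+O(|\tau|^{r+1})$$
uniformly in $n$. Take $\rho>0$ small, and then $\delta_0$ much smaller. For $|\tau|\le\delta_0$, the block $w_n$ is then admissible on the ball of radius $2\rho$ around $\zeta_{n-1}(0)$, with $|\lambda_{w_n}|>2$ there.

Let $V_0$ be the part over $|y-y_0(0)|\le\rho$ of the image under $h_0^{m_0}$ of a short segment through $o(t)$ with direction $v(t)$. Inductively, let $V_n$ be the part of $h_{w_n}(V_{n-1})$ over $|y-y_n(0)|\le\rho$. The horizontal distance $d_n$ from $\zeta_n(\tau)$ to $V_n$ satisfies $d_n\le\frac12d_{n-1}+C|\tau|^{r+1}$. So it remains $O(|\tau|^{r+1})$, and $V_n$ stays in the ball of radius $2\rho$ around $\zeta_n(0)$. Since the blocks expand vertically, each $V_n$ is a vertical graph over the whole interval.

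Let $g_n$ be the inverse of the block, as a map from $V_n$ to $V_{n-1}$ written in the coordinate $y$. Then
$$|\partial_yg_n|\le3/4,\qquad g_n(t,y_n(\tau))=y_{n-1}(\tau)+O(|\tau|^{r+1}).$$
Summing a geometric series, we get
\begin{equation}\label{err}
|g_1\circ\dots\circ g_n(t,y)-y_0(\tau)|\le C|\tau|^{r+1}+C(3/4)^n .
\end{equation}

Next apply to $V_n$ letters $\pm$ that keep the orbit of $\zeta_n(0)$ in $\{|y|\le1\}$, as in the proof of (B$_0$). After each letter, cut the graph at $|y|=2$. These letters expand vertically by about $3/2$, and $\ell_\pm([-2,2])\supset[-9/4,9/4]$. So a number of letters depending only on $\rho$ produces a graph over $[-2,2]$. Apply $n$ more letters $+$, and call the result $\gamma_n$.

Item (1) holds by construction, and it defines $\varphi_n$. Item (3) follows from (a) and (c). The ordinate of $h_0^{m_0}(o(t))$ is $y_0(\tau)+O(|\tau|^{r+1})$, so \eqref{err} gives item (4). Finally, reducing $\delta_0$, choose $U_\pm$ inside $h_\pm h_0^{m_1}(D)$ for all $|\tau|\le\delta_0$. The initial segment lies in $h_\pm(D)$, and our words do not contain $0^{m_1}$, by \eqref{runs}. So \eqref{sep} and (F$_1$) give item (2).
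\end{proof}

\subsection{Closing the orbit}

\begin{proof}[Proof of Proposition \ref{p.sink}]
At $t_0$ the orbits of $c$ and $c'$ converge to the saddle, whereas $o_\pm$ are preimages of $q$. So we may shrink $U_\pm$ until their closures miss the points $c,\dots,F^m(c)$ and $c',\dots,F^{m'}(c')$. Fix smooth functions $\chi_\pm$ supported in $U_\pm$ and equal to $1$ near $o_\pm(t_0)$. We choose first $\delta$ small, then $n$ large, and then $j$ large.

\emph{First segment.} By (F$_2$), Lemma \ref{l.con}(3) and the implicit function theorem, there is a critical point $c_n(t)$ of $F_t^m$ whose image lies on the graph of $\gamma_n^+(t,\cdot)$. Moreover $c_n\to c$ in $C^\infty$. The kernel $\mathcal K_t$ of $DF_t^m(c_n(t))$ is vertical, and its image is horizontal. Put
$$z_+(t)=F_t^{m+N_n^+}(c_n(t)).$$
The image of the derivative along this segment is a horizontal line $\mathcal H_t$.

\emph{Second segment.} Consider the horizontal line fields
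$$E_j(t,z)=D(h_+h_0^j)(z)^{-1}\mathcal H_t$$
on $D$. For fixed $n$ they converge to $E^{uu}$ in $C^\infty$, by (b). By (F$_3$) and the implicit function theorem, there is a point $c'_{n,j}(t)$ whose image under $F_t^{m'}$ lies on the graph of $\gamma_n^-(t,\cdot)$, and at which $DF_t^{m'}$ sends $E_j$ into the tangent line of that graph. For $n$ large and then $j$ large, it is $C^{r+1}$-close to $c'(t)$. Put
$$z_-(t)=F_t^{m'+N_n^-}(c'_{n,j}(t)).$$
By Lemma \ref{l.con}(1), the derivative along this segment sends $E_j$ into $\RR v_-(t)$.

\emph{Size of the errors.} By Lemma \ref{l.con}(3), the functions $z_\pm-o_\pm$ are bounded in $C^{r+1}$ independently of $\delta$, $n$ and $j$. By Lemma \ref{l.con}(4), they are $O(\delta^{r+1})$ on $B(t_0,\delta)$ once $n$ is large. Interpolation on this ball gives
\begin{equation}\label{small}
|\partial_t^\beta(z_\pm-o_\pm)|\le C\delta^{r+1-|\beta|}\qquad(|\beta|\le r).
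\end{equation}

\emph{The perturbation.} Let $A_t^+$ be the translation that takes $z_+(t)$ to $h_+h_0^j(c'_{n,j}(t))$. Let $A_t^-$ be the affine map that takes $z_-(t)$ to $h_-h_0^j(c_n(t))$, and whose linear part is the shear $(x,y)\mapsto(x+\varsigma y,y)$ sending $v_-(t)$ into $D(h_-h_0^j)\mathcal K_t$. By (a), as $j\to\infty$ these maps converge, in $C^\infty$ in $t$, to the translations by $o_\pm(t)-\lim_jz_\pm(t)$.

Fix a smooth function $\vartheta$ supported in the unit ball of $\RR^k$ and equal to $1$ on the ball of radius $1-\varepsilon$. Define
$$\tilde F_t=F_t\circ\Big(\id+\vartheta(\tau/\delta)\sum_\pm\chi_\pm\cdot(A_t^\pm-\id)\Big).$$
By \eqref{small}, for large $j$ this family is at $C^r$ distance $O(\delta)$ from $(F_t)$. This is less than $\varepsilon$ when $\delta$ is small.

\emph{The sink.} Let $t\in B(t_0,(1-\varepsilon)\delta)$. The two segments meet $U_+\cup U_-$ only at their endpoints $z_\pm(t)$, near which $\chi_\pm=1$. The orbit of $c_n(t)$ under $\tilde F_t$ therefore follows the first segment to $z_+(t)$. It then follows the inverse of $h_+h_0^j$ to $c'_{n,j}(t)$, and the second segment to $z_-(t)$. Finally it follows the inverse of $h_-h_0^j$ back to $c_n(t)$. The intermediate points of the two passages near the source lie in $h_0(D)$ or outside $\hat D$, where the map is unchanged.

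So $c_n(t)$ is periodic. This loop visits $U_+$ exactly once, so the least period is greater than $j$, which we take greater than $1/\varepsilon$.

Let $\mathcal A$ be the derivative of the return map at $c_n(t)$. Its kernel contains $\mathcal K_t$. Along the four pieces of the orbit, the tangent plane is sent successively into $\mathcal H_t$, $E_j$, $\RR v_-(t)$ and $\mathcal K_t$. Hence $\mathcal A^2=0$, and the orbit is a sink.
\end{proof}

\end{document}
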